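\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Mp}{M^{3\times 3}_+}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cof}{\operatorname{cof}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Incompatible wells and quasiconvex energies without minimizers in three-dimensional elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:} We construct a smooth, frame-indifferent, quasiconvex stored energy in $\R^3$, with $W(F)\ge |F|^3+(\det F)^{-s}-C$, for which a displacement problem with linear boundary values has no minimizer. This answers the first of Ball's open problems in elasticity in the negative. The main tool is a rigidity estimate which also proves Kinderlehrer's two-well conjecture in every dimension.

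\section{Introduction}

The purpose of this paper is to show that the existence theory of Nonlinear Elasticity does not extend from polyconvex to quasiconvex materials. In this theory one minimizes
$$\I(f)=\int_\Omega W(Df)\,dx$$
over deformations $f$ of a body $\Omega\subset\R^3$. The stored energy $W$ is finite on $\Mp=\{F:\det F>0\}$ and equals $+\infty$ elsewhere. It is \emph{frame-indifferent}, that is, $W(RF)=W(F)$ for $R\in SO(3)$, and
\begin{equation}\label{eq:blowup}
W(F)\to\infty\quad\text{as }\det F\to0_+.
\end{equation}
The direct method requires that the limit of a minimizing sequence be admissible and that $\I$ be lower semicontinuous along the sequence. For homeomorphisms, orientation is known to survive the limit under very weak bounds: see \cite{HM,HO} for Sobolev spaces and Petr \cite{Petr} for $BV$. We study the second requirement.

For finite integrands with $0\le W(F)\le C(1+|F|^p)$, weak lower semicontinuity in $W^{1,p}$ is equivalent to quasiconvexity (\cite{Morrey}, \cite{AF}). This upper bound contradicts \eqref{eq:blowup}. Ball's existence theorem (\cite{Ball77}, \cite{MQY}) needs only the lower bound $W\ge c(|F|^2+|\cof F|^{3/2})-C$, but it assumes polyconvexity. Problem 1 in \cite{Ball02} asks for an existence theorem for quasiconvex $W$ satisfying \eqref{eq:blowup}. Under weaker lower bounds, cavitation can destroy lower semicontinuity \cite{BM}. If $W\ge c|F|^3-C$, there is no cavitation, and we know of no earlier counterexample in $\R^3$. Positive results are available under stronger convexity assumptions (\cite{Kristensen}, \cite{CD}) and for planar bi-Lipschitz maps \cite{BK16}; see the survey \cite{BK17}.

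A frame-indifferent function vanishes on a union of \emph{wells} $SO(n)H$, so we need to know when a gradient can pass from one well to others. Our first result rules this out as soon as the well is longer than the other matrices on a single two-dimensional plane.

\begin{theorem}\label{thm:wells}
Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. Let $H\in\R^{n\times n}$ be invertible, $L\subset\R^{n\times n}$ compact and non-empty, and $\Pi\subset\R^n$ a two-dimensional subspace. Assume that either
\begin{itemize}
\item[(a)] $S=SO(n)H$ and $|X\xi|<|H\xi|$ for all $X\in L$, $\xi\in\Pi\setminus\{0\}$, or
\item[(b)] $S=H\,SO(n)$ and $|X^T\xi|<|H^T\xi|$ for all $X\in L$, $\xi\in\Pi\setminus\{0\}$.
\end{itemize}
Then there is $C$ such that every $f\in W^{1,2}(\Omega,\R^n)$ satisfies
$$\min\Big\{\int_\Omega\dist^2(Df,S),\ \int_\Omega\dist^2(Df,L)\Big\}\le C\int_\Omega\dist^2(Df,S\cup L).$$
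\end{theorem}

Kinderlehrer conjectured that two wells without rank-one connections support no microstructure (\cite{Kinderlehrer}, see also \cite{Muller}). This was proved for $n=2$ in \cite{Sverak}, and under additional restrictions on the wells in \cite{Matos} and \cite{DKMS}. Quantitative versions for strongly incompatible wells are in \cite{CM} and \cite{DLS}. To our knowledge the general case was open for $n\ge3$. It follows from Theorem \ref{thm:wells}.

\begin{cor}\label{cor:two}
Let $n\ge 2$, let $H_1,H_2\in\R^{n\times n}$ be invertible and suppose that $K=SO(n)H_1\cup SO(n)H_2$ contains no two matrices whose difference has rank one. Then for every bounded Lipschitz domain $\Omega$ there is $C$ such that
$$\min_{F\in K}\|Df-F\|_{L^2(\Omega)}\le C\|\dist(Df,K)\|_{L^2(\Omega)}\quad\text{for all }f\in W^{1,2}(\Omega,\R^n).$$
\end{cor}

Our main result shows that Ball's existence theorem becomes false if polyconvexity is replaced by quasiconvexity. We write $\mathcal A=Ax+W^{1,1}_0(\Omega,\R^3)$.

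\begin{theorem}\label{thm:main}
Let $p>3$, $s>0$ and let $\mathcal C\subset\Mp$ be compact. There exist a frame-indifferent quasiconvex $W\in C^\infty(\Mp)$, constants $q,C$ and a matrix $A\in\Mp$ such that $W(F)=|F|^2-2\log\det F$ on $\mathcal C$,
\begin{equation}\label{eq:growth}
|F|^3+(\det F)^{-s}-C\le W(F)\le C\big(1+|F|^q+(\det F)^{-s}\big)\quad\text{on }\Mp,
\end{equation}
and the following holds for every bounded Lipschitz domain $\Omega\subset\R^3$.
\begin{itemize}
\item[(i)] The infimum of $\I$ over $\mathcal A$ is finite and is not attained.
\item[(ii)] There is a minimizing sequence of sense-preserving homeomorphisms which converges to $Ax$ uniformly and weakly in $W^{1,p}$.
\end{itemize}
\end{theorem}

By (ii), there is also no minimizer among continuous maps, among homeomorphisms or among their weak limits. Since $Ax$ minimizes $\I$ among Lipschitz maps, we also obtain a Lavrentiev gap with linear boundary values. The gaps in \cite{FHM}, \cite{AKM} and \cite{BHMR} concern polyconvex energies.

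Stronger coercivity does not restore lower semicontinuity. Moreover, the failure can be caused by the blow-up \eqref{eq:blowup} alone.

\begin{theorem}\label{thm:more}
Let $s\ge2$. In each of the following two cases there exist a frame-indifferent $W\in C^\infty(\Mp)$ and $A\in\Mp$ with the stated properties, for every bounded Lipschitz domain $\Omega\subset\R^3$.
\begin{itemize}
\item[(a)] Given $p>3$, the function $W$ is quasiconvex and, for some $q$,
$$c\big(|F|^p+(\det F)^{-s}\big)-C\le W(F)\le C\big(1+|F|^q+(\det F)^{-s}\big).$$
There are homeomorphisms $f_k\in\mathcal A$ converging weakly in $W^{1,p}$ to $Ax$ with $\limsup_k \I(f_k)<\I(Ax)$.
\item[(b)] The function $W$ is quasiconvex with respect to $C_c^\infty$ test functions and, for some $p>3$ and $s'\ge s$,
$$c\big(|F|^p+(\det F)^{-s}\big)\le W(F)\le C\big(1+|F|^p+(\det F)^{-s'}\big).$$
There are uniformly Lipschitz homeomorphisms $f_k\in\mathcal A$ converging uniformly to $Ax$ with $\limsup_k \I(f_k)<\I(Ax)$.
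\end{itemize}
In both cases $\I(f)+\int_\Omega|f(x)-Ax|^2\,dx$ has no minimizer in $\mathcal A$.
\end{theorem}

Our energies are not isotropic, their upper and lower bounds do not match, and they are not $W^{1,p}$-quasiconvex in the sense of \cite{BM}. We do not decide whether an existence theorem holds under one of these additional assumptions.

Section \ref{sec:intuition} explains the geometry behind the proofs, and Section \ref{sec:prelim} lists the known results that we use. Theorem \ref{thm:wells} and Corollary \ref{cor:two} are proved in Section \ref{sec:wells}. Section \ref{sec:qc} contains the construction of the energy, followed by the proofs of Theorems \ref{thm:main} and \ref{thm:more}.

\subsection{Geometric intuition}\label{sec:intuition}

\subsubsection{Intuition behind the proof of Theorem \ref{thm:wells}}

Suppose that $Df\in L$ on a set $E$ of small density $\theta$ in a ball and that $Df\in SO(n)$ elsewhere. Then $Df$ is close to one rotation, say $I$. Outside $E$ the linear strain $\sym(I-Df)$ is positive semidefinite and quadratic in the angle of rotation, so its total mass is of order $\theta$. On $E$ the strain is positive on $\Pi$, and we can give the other directions a small weight. The compatibility condition for linear strains then produces a uniformly elliptic matrix field with zero double divergence. Such a field cannot concentrate: being of order one on $E$ forces a mass of order $\theta^{1-1/n}$. Hence the density $\theta$ never occurs. As the density depends continuously on the ball, $Df$ cannot pass from $SO(n)$ to $L$.

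The use of the Monge--Amp\`ere equation to exclude concentration of positive matrix fields comes from \cite{FS}, \cite{Serre} and \cite{GRS}. For the relation between incompatible sets and estimates of transition layers, see \cite{BJ}.

\subsubsection{Intuition behind the proof of Theorem \ref{thm:main}}

We use a staircase laminate, a device introduced in \cite{Faraco} and developed in \cite{CFM} and \cite{AFS}. A matrix $A_j$ is split into a matrix $K_j$, which takes almost all the volume, and a much larger matrix $A_{j+1}$, which is split again. This gives homeomorphisms with highly integrable gradients close to the matrices $K_j$.

The new point is that each $K_j$ is longer than all its predecessors on a plane, which turns with $j$. By Theorem \ref{thm:wells}, a map can use the well $SO(3)K_j$ only if it also uses a higher well or leaves the wells. A Lipschitz map has a highest well, so it has to leave the wells, while the infinite staircase does not. Therefore there is a quasiconvex function which vanishes on the wells and is positive at $A_0$.

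\section{Preliminaries}\label{sec:prelim}

We write $|F|$ for the Euclidean norm of a matrix, $F:G=\tr(F^TG)$ and $\sym F=\frac12(F+F^T)$. Inequalities between symmetric matrices are meant in the sense of quadratic forms. We put $B_r=B(0,r)$ and $Q=(0,1)^3$. The positive constants $c$ and $C$ may differ at each occurrence.

\subsection{Quasiconvexity}

A function $W:\R^{3\times3}\to\R\cup\{\infty\}$ is \emph{quasiconvex} if
$$\int_U W(F+D\varphi)\,dx\ge|U|\,W(F)$$
for every matrix $F$, every bounded open set $U$ and every Lipschitz $\varphi$ vanishing on $\partial U$. Polyconvex functions, that is, convex functions of $(F,\cof F,\det F)$, are quasiconvex. If $W$ is quasiconvex and $B$ is invertible, then $W(FB)$ and $W(BF)$ are quasiconvex functions of $F$. If $f\in\mathcal A$ and $Df\in L^3$, then
\begin{equation}\label{eq:null}
\int_\Omega Df=|\Omega|A\quad\text{and}\quad\int_\Omega\det Df=|\Omega|\det A.
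\end{equation}

\begin{proposition}[{\cite[Theorem 6.9]{Dacorogna}}]\label{prop:envelope}
Let $g:\R^{3\times3}\to[0,\infty)$ be continuous. Then
$$g^{qc}(F)=\inf\Big\{\int_Q g(F+D\varphi):\varphi\in W_0^{1,\infty}(Q,\R^3)\Big\}$$
is continuous and quasiconvex.
\end{proposition}

\subsection{Rigidity and truncation}

\begin{theorem}[{\cite[Theorem 3.1 and Proposition A.1]{FJM}}]\label{thm:FJM}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. There is $C$ such that for every $f\in W^{1,2}(\Omega,\R^n)$ the following holds.
\begin{itemize}
\item[(i)] There is $R\in SO(n)$ with $\int_\Omega|Df-R|^2\le C\int_\Omega\dist^2(Df,SO(n))$.
\item[(ii)] For every $\lambda>0$ there is $\tilde f\in W^{1,\infty}(\Omega,\R^n)$ with $|D\tilde f|\le C\lambda$ and $\int_\Omega|Df-D\tilde f|^2\le C\int_{\{|Df|>\lambda\}}|Df|^2$.
\end{itemize}
\end{theorem}

After a linear change of variables, (i) applies to every set $SO(n)H$ or $H\,SO(n)$ with $H$ invertible.

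\subsection{The Monge--Amp\`ere equation}

The first estimate below is Aleksandrov's maximum principle combined with convexity. The second is proved in \cite{DFS} and \cite{Schmidt}. See also \cite{Figalli}.

\begin{theorem}\label{thm:MA}
Let $g$ be measurable with $1\le g\le\lambda$ on $B_3\subset\R^n$. Let $\psi\in C(\overline{B_3})$ be the convex Aleksandrov solution of $\det D^2\psi=g$ with $\psi=0$ on $\partial B_3$. Then
$$|\psi|+|\nabla\psi|\le C(n)\Big(\int_{B_3}g\Big)^{1/n}\quad\text{on }B_2.$$
Moreover, there is $\gamma=\gamma(n,\lambda)\in(1,2]$ such that $\psi\in W^{2,\gamma}(B_2)$ and $\|D^2\psi\|_{L^\gamma(B_2)}\le C(n,\lambda)$. The equation holds almost everywhere.
\end{theorem}

\subsection{Laminates}

A continuous map on an open set $U$ is \emph{piecewise affine} if it is affine on each of countably many disjoint open sets which cover almost all of $U$.

\begin{lemma}[{\cite[Lemma 3.1]{MS}}]\label{lem:laminate}
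Let $F=(1-\rho)F_0+\rho F_1$, where $0<\rho<1$ and $F_1-F_0$ has rank one. Let $U$ be bounded and open and let $0<\varepsilon<\frac12|F_1-F_0|$. Then there is a piecewise affine Lipschitz map $f$ such that $f=Fx$ on $\partial U$, $|f-Fx|\le\varepsilon$ on $U$, and
$$|\{|Df-F_0|\le\varepsilon\}|=(1-\rho)|U|,\qquad|\{|Df-F_1|\le\varepsilon\}|=\rho|U|.$$
\end{lemma}

\section{Incompatible wells in $\R^n$}\label{sec:wells}

We replace $f$ by $f\circ H^{-1}$ in case (a) of Theorem \ref{thm:wells} and by $H^{-1}f$ in case (b). Thus we may assume that $H=I$ and $S=SO(n)$. By compactness there is $c_0>0$ such that for every $R\in SO(n)$ there is a plane $\Pi_R$ with
\begin{equation}\label{eq:plane}
\xi\cdot(I-R^TX)\xi\ge c_0|\xi|^2\quad\text{for all }X\in L,\ \xi\in\Pi_R.
\end{equation}
Indeed, $\xi\cdot R^TX\xi$ is bounded by $|X\xi||\xi|$ and by $|X^TR\xi||\xi|$. So we take $\Pi_R=\Pi$ in case (a) and $\Pi_R=R^T\Pi$ in case (b). We put $K=SO(n)\cup L$.

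\begin{lemma}\label{lem:M}
For every $R\in SO(n)$ there is a linear map $\mathcal M$ from $\R^{n\times n}$ to symmetric matrices, with norm at most $C(n)$, such that
\begin{equation}\label{eq:divdiv}
\int_{B_4}\mathcal M(Dv):D^2\phi=0\quad\text{for }v\in W^{1,\infty}(B_4,\R^n),\ \phi\in W_0^{2,1}(B_4),
\end{equation}
and
\begin{equation}\label{eq:elliptic}
c|R-X|^2I\le\mathcal M(I-R^TX)\le C|R-X|^2I\quad\text{for }X\in K.
\end{equation}
The constants do not depend on $R$.
\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $\Pi_R$. For small $\sigma\in(0,1)$ put $\Gamma=\pi+\sigma(I-\pi)$ and $\Sigma=\Gamma^2$. Define
$$\mathcal M(G)=(\Sigma:G)\Sigma-\Sigma(\sym G)\Sigma=\Gamma\big((\tr Y)I-Y\big)\Gamma,\qquad Y=\Gamma(\sym G)\Gamma.$$
For $\phi\in C_c^\infty(B_4)$, integration by parts turns the integral in \eqref{eq:divdiv} into
$$-\int_{B_4}\sum_{i,j,k,l}v_k\big(\Sigma_{kl}\Sigma_{ij}-\Sigma_{ki}\Sigma_{lj}\big)\partial_i\partial_j\partial_l\phi,$$
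which vanishes by symmetry in $i$ and $l$. The general case follows by density.

Now let $G=I-R^TX$, so that $|G|=|R-X|$. Note that if $Y\ge0$, then $(\tr Y)I-Y$ is bounded from below by the second largest eigenvalue of $Y$.

If $X\in L$, then $c_0\le|G|\le C$ and $Y=\pi(\sym G)\pi+O(\sigma)$. By \eqref{eq:plane}, $\pi(\sym G)\pi\ge c_0\pi$. Hence $(\tr Y)I-Y\ge(c_0-C\sigma)I$. We fix $\sigma$ with $C\sigma\le c_0/2$ and obtain \eqref{eq:elliptic} for $X\in L$.

If $X\in SO(n)$, then $\sym G=\frac12G^TG\ge0$, which gives the upper bound. The non-zero eigenvalues of $\sym G$ are the numbers $1-\cos\alpha$, where $\alpha$ runs through the angles of the rotation $R^TX$, and each has even multiplicity. So the second largest eigenvalue of $\sym G$ is at least $|G|^2/(2n)$, and that of $Y$ is at least $\sigma^2|G|^2/(2n)$. This gives the lower bound.
\end{proof}

For a given map $f$ we write
$$d=\dist(Df,K),\qquad E=\{x:\dist(Df(x),L)<\dist(Df(x),SO(n))\}.$$

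\begin{lemma}[Forbidden Density Lemma]\label{lem:gap}
For every $M>0$ there are $\theta,\varepsilon\in(0,1)$ with the following property. If $|Df|\le M$ on $B(x,4r)$ and $\int_{B(x,4r)}d^2\le\varepsilon r^n$, then
$$|E\cap B(x,r)|\ne\theta|B(x,r)|.$$
\end{lemma}

\begin{proof}
By scaling we assume that $x=0$ and $r=1$. Suppose that $|E\cap B_1|=\theta|B_1|$. Unless indicated, the constants below do not depend on $\theta$ and $\varepsilon$.

Choose a measurable map $X:B_4\to K$ with $|Df-X|=d$ and $X\in L$ on $E$. Since $\dist(Df,SO(n))\le d+C\chi_E$, Theorem \ref{thm:FJM}(i) on $B_1$ gives a rotation $R$ such that $w=|R-X|^2$ satisfies
\begin{equation}\label{eq:smallmass}
\int_{B_1}w\le C(\theta+\varepsilon).
\end{equation}
Put $\mathsf M=\mathcal M(I-R^TX)$. By \eqref{eq:elliptic} we have $cwI\le\mathsf M\le CwI$, and $w\ge c_0^2$ on $E$. By \eqref{eq:divdiv} with $v=x-R^Tf$,
\begin{equation}\label{eq:test}
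\int_{B_4}\mathsf M:D^2\phi\le C\int_{B_4}d\,|D^2\phi|\quad\text{for }\phi\in W_0^{2,1}(B_4).
\end{equation}

First we extend \eqref{eq:smallmass} to a larger ball. Take $\phi=\varrho^m$, where $\varrho=16-|x|^2$. Then
$$D^2\phi=2m\varrho^{m-2}\big(2(m-1)x\otimes x-\varrho I\big).$$
If $m$ is a large fixed number, then $\mathsf M:D^2\phi\ge\varrho^{m-2}w$ on $B_4\setminus B_1$, while $\mathsf M:D^2\phi\ge-Cw$ on $B_1$. Thus \eqref{eq:test} and \eqref{eq:smallmass} yield
\begin{equation}\label{eq:doubling}
\int_{B_2}w\le C\int_{B_1}w+C\int_{B_4}d\le C(\theta+\varepsilon^{1/2}).
\end{equation}

Next let $\psi$ be given by Theorem \ref{thm:MA} with $g=1+\theta^{-1}\chi_{E\cap B_1}$. Since $\int_{B_3}g=|B_3|+|B_1|$, we have $|\psi|+|\nabla\psi|\le C$ on $B_2$. Also $\|D^2\psi\|_{L^\gamma(B_2)}\le C(\theta)$, where $\gamma=\gamma(\theta)$. We have $\mathsf M:D^2\psi\ge0$ almost everywhere, and on $E\cap B_1$
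$$\mathsf M:D^2\psi\ge c\,\Delta\psi\ge c\,(\det D^2\psi)^{1/n}\ge c\,\theta^{-1/n}.$$
We use \eqref{eq:test} with $\phi=\zeta\psi$, where $\zeta\in C_c^\infty(B_2)$, $\zeta\ge0$ and $\zeta=1$ on $B_1$. Since $|D^2\phi-\zeta D^2\psi|\le C\chi_{B_2}$, H\"older's inequality gives
$$c\,\theta^{1-1/n}\le C\int_{B_2}w+C(\theta)\|d\|_{L^{\gamma/(\gamma-1)}(B_2)}.$$
The function $d$ is bounded in terms of $M$, and $\gamma/(\gamma-1)\ge2$. By \eqref{eq:doubling} we conclude that
$$c\,\theta^{1-1/n}\le C(\theta+\varepsilon^{1/2})+C(\theta,M)\,\varepsilon^{1-1/\gamma}.$$
This is false if we choose first $\theta$ and then $\varepsilon$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wells}]
Let $\lambda=2\max_{X\in K}|X|$. Where $|Df|>\lambda$ we have $|Df|\le2d$. By Theorem \ref{thm:FJM}(ii) we may therefore assume that $|Df|\le M$, with $M$ depending only on $\Omega$ and $K$. Take $\theta$ and $\varepsilon$ from Lemma \ref{lem:gap}.

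Write $\delta(y)=\dist(y,\partial\Omega)$. A bounded Lipschitz domain is a John domain. So there is $x_0\in\Omega$ such that every $x\in\Omega$ can be joined to $x_0$ by a path in $\Omega$ whose points $y$ satisfy $\delta(y)\ge c|y-x|$. Consider first the balls $B(x,r)$ with $0<r\le\delta(x)/4$, and then the balls $B(y,\delta(y)/4)$ with $y$ running along the path. This is a continuous family which ends at $B_*=B(x_0,\delta(x_0)/4)$. Each of its members $B(y,r)$ satisfies
$$B(y,4r)\subset\Omega\cap B(x,Cr).$$

Let $Z$ be the set where the Hardy--Littlewood maximal function of $d^2\chi_\Omega$ exceeds $c_1\varepsilon$. Then $|Z|\le C\int_\Omega d^2$. If $c_1$ is small and $x\notin Z$, then Lemma \ref{lem:gap} applies to every ball of the family, so the density of $E$ in these balls never equals $\theta$. As $r\to0$, the density in $B(x,r)$ tends to $1$ for almost every $x\in E$ and to $0$ for almost every $x\in\Omega\setminus E$.

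Consequently, if $|E\cap B_*|\le\theta|B_*|$, then almost all of $E$ lies in $Z$. Otherwise almost all of $\Omega\setminus E$ lies in $Z$. The theorem follows because
\[
\dist(Df,SO(n))\le d+C\chi_E\quad\text{and}\quad\dist(Df,L)\le d+C\chi_{\Omega\setminus E}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
If the wells coincide, this is Theorem \ref{thm:FJM}(i). Otherwise we claim that $H_1^TH_1-H_2^TH_2$ is definite on some plane. If not, it has at most one positive and at most one negative eigenvalue, so it equals $a\otimes a-b\otimes b$ for some vectors $a,b$. Then $|H_1\xi|=|H_2\xi|$ on a hyperplane orthogonal to $a-b$, and there is $R\in SO(n)$ with $RH_2=H_1$ on this hyperplane. Thus $RH_2-H_1$ has rank at most one, which is excluded.

After exchanging the wells if necessary, Theorem \ref{thm:wells}(a) applies with $H=H_1$ and $L=SO(n)H_2$. It remains to apply Theorem \ref{thm:FJM}(i) to the well which realizes the minimum.
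\end{proof}

\section{Quasiconvex energies in $\R^3$}\label{sec:qc}

\subsection{Non-existence of minimizers -- new tools}

Let $O$ be the rotation by $\pi/2$ about the third axis and let $\nu_j=O^j(2,0,1)$ for $j\in\Z$. Thus $\nu_{j+4}=\nu_j$ and
$$\nu_0=(2,0,1),\quad\nu_1=(0,2,1),\quad\nu_2=(-2,0,1),\quad\nu_3=(0,-2,1).$$
We have $|\nu_j|^2=5$, $\nu_j\cdot\nu_{j+1}=1$ and $\nu_j\cdot\nu_{j+2}=-3$. Up to a multiple, the only linear relation between these four vectors is $\nu_0+\nu_2=\nu_1+\nu_3$. For $\Lambda>1$ and $\eta>0$ we define
$$P_j=\nu_j\otimes\nu_j,\qquad A_j=\sum_{i\le j}\Lambda^iP_i,\qquad K_j=A_j-\eta\Lambda^{j+1}P_{j+1}.$$
The matrix $A_{j+1}-K_j$ has rank one, and
\begin{equation}\label{eq:split}
A_j=(1-\rho)K_j+\rho A_{j+1},\qquad\rho=\frac{\eta}{1+\eta}.
\end{equation}
The construction is self-similar: $K_j=\Lambda^jO^jK_0O^{-j}$, and likewise for $A_j$. In particular $K_{j+4}=\Lambda^4K_j$.

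\begin{lemma}[Staircase Lemma]\label{lem:stair}
There are $\Lambda>1$ and a plane $\Pi$ such that for every sufficiently small $\eta>0$ the following holds with some $c>0$.
\begin{itemize}
\item[(i)] Each $K_j$ is a linear combination of $P_0,\dots,P_3$ with all coefficients at least $c\Lambda^j$. In particular it is positive definite.
\item[(ii)] $|K_i\xi|\le(1-c)|K_0\xi|$ for all $i<0$ and $\xi\in\Pi$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\tau=1/\Lambda$. Then
$$A_0=(1-\tau^4)^{-1}(P_0+\tau P_3+\tau^2P_2+\tau^3P_1),$$
which gives (i) for small $\eta$. Define $v\in\R^3$ by
$$v\cdot\nu_0=0,\qquad v\cdot\nu_1=1-3\tau,\qquad v\cdot\nu_2=1-\tau^2.$$
Then $v\cdot\nu_3=3\tau-\tau^2$, and
$$z:=\tau^{-2}A_0v=(1-\tau^4)^{-1}\big((3-\tau)\nu_3+(1-\tau^2)\nu_2+(\tau-3\tau^2)\nu_1\big).$$
Hence $z\cdot\nu_0=0$. As $\tau\to0$ we have $z\to3\nu_3+\nu_2=(-2,-6,4)$, so $|z|^2\to56$ and $z\cdot\nu_1\to-8$.

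Let $\Pi$ be spanned by $v$ and $\nu_0$, and write $\xi=a\tau^{-2}v+b\nu_0$. Up to errors of size $O(\tau)(|a|+|b|)$, uniformly in $i$, we have
$$A_0\xi=az+5b\nu_0,\qquad A_{-2}\xi=a\nu_2,\qquad A_i\xi=0\quad\text{for }i\le-3.$$
Since $|\nu_2|^2=5$ and $|5\nu_0|^2=125$, we can fix $\tau<1/3$ so small that $z\cdot\nu_1<0$ and
$$|A_0\xi|^2-|A_i\xi|^2\ge50(a^2+b^2)\quad\text{for all }i\le-2.$$
We have $|K_i-A_i|\le5\eta\Lambda$ for $i\le0$. So (ii) holds for all $i\le-2$ once $\eta$ is small.

It remains to treat $K_{-1}=A_0-(1+\eta)P_0$. Here $P_0\xi=5b\nu_0$. Moreover $\nu_0\cdot A_0\xi=b\,\nu_0\cdot A_0\nu_0$, because $z\cdot\nu_0=0$, and $\nu_0\cdot A_0\nu_0\ge25$. Therefore, for $\eta\le1/5$,
\begin{equation}\label{eq:first}
|A_0\xi|^2-|K_{-1}\xi|^2\ge(1+\eta)\big(250-125(1+\eta)\big)b^2\ge100b^2.
\end{equation}
On the other hand, $K_0=A_0-\eta\Lambda P_1$ gives
$$|K_0\xi|^2-|A_0\xi|^2\ge-2\eta\Lambda(\nu_1\cdot\xi)(\nu_1\cdot A_0\xi).$$
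The right-hand side is a quadratic form in $(a,b)$. Its coefficient at $a^2$ is positive, since $\nu_1\cdot v>0>\nu_1\cdot z$. So it is at least $\eta(c'a^2-C'b^2)$, where $c',C'>0$ depend only on $\tau$. Adding \eqref{eq:first}, we see that $|K_0\xi|^2-|K_{-1}\xi|^2$ is positive definite on $\Pi$ for small $\eta$.
\end{proof}

Let $p>3$ be given. From now on we fix $\Lambda$ and $\eta$ as in Lemma \ref{lem:stair}, with $\eta$ so small that
\begin{equation}\label{eq:rho}
\rho\Lambda^p<1.
\end{equation}

\begin{lemma}\label{lem:homeo}
Let $j_0\in\Z$ and let $\Omega$ be a bounded Lipschitz domain. For every small $\varepsilon>0$ there is a piecewise affine map $f\in A_{j_0}x+W_0^{1,p}(\Omega,\R^3)$ such that $|f-A_{j_0}x|\le\varepsilon$ and
$$|\{|Df-K_j|\le\varepsilon\}|=(1-\rho)\rho^{j-j_0}|\Omega|\quad\text{for all }j\ge j_0.$$
It is a sense-preserving homeomorphism of $\Omega$ onto $A_{j_0}\Omega$. Both $\|Df\|_{L^p}$ and the Lipschitz constant of $f^{-1}$ are bounded independently of $\varepsilon$.
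\end{lemma}

\begin{proof}
Start with $f_0=A_{j_0}x$ and $U_0=\Omega$. Let $j=j_0+m$. Suppose that $f_m$ is Lipschitz and piecewise affine, and that $U_m$ is a union of its affine pieces with
$$|U_m|=\rho^m|\Omega|\quad\text{and}\quad|Df_m-A_j|\le(1-2^{-m})\varepsilon\text{ on }U_m.$$
On each piece of $U_m$ write $Df_m=A_j+Y$. By \eqref{eq:split} we can apply Lemma \ref{lem:laminate} there, with $F_0=K_j+Y$, $F_1=A_{j+1}+Y$ and tolerance $2^{-m-1}\varepsilon$. This defines $f_{m+1}$. Let $U_{m+1}$ be the union of the new pieces on which the gradient is close to $F_1$.

We have $|f_{m+1}-f_m|\le2^{-m-1}\varepsilon$ and $\int_\Omega|Df_{m+1}-Df_m|^p\le C(\rho\Lambda^p)^m$. By \eqref{eq:rho}, the maps $f_m$ converge uniformly and in $W^{1,p}$ to a map $f$ with the required distribution of gradients.

Extend $f$ by $A_{j_0}x$ to $\R^3$. For small $\varepsilon$, Lemma \ref{lem:stair}(i) gives $\sym Df\ge cI$ almost everywhere. By mollification, $(f(x)-f(y))\cdot(x-y)\ge c|x-y|^2$ for all $x,y$. So $f$ is a sense-preserving homeomorphism of $\R^3$ whose inverse is $c^{-1}$-Lipschitz.
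\end{proof}

The next proposition is the place where Theorem \ref{thm:wells} enters.

\begin{proposition}\label{prop:V}
There are $q\ge p$, $\delta_1>0$ and a frame-indifferent quasiconvex function $V:\R^{3\times3}\to[0,\infty)$, smooth on $\Mp$, such that
\begin{itemize}
\item[(i)] $V(F)\le C|F|^q$ and $V(\Lambda^4F)=\Lambda^{4q}V(F)$,
\item[(ii)] $V(F)=0$ whenever $|F-K_j|\le\delta_1\Lambda^j$ for some $j\in\Z$,
\item[(iii)] $V(A_0)>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $S_j=SO(3)K_j$ and
$$L_j=\Big\{X:\dist\Big(X,\{0\}\cup\bigcup_{i<j}S_i\Big)\le\delta_0\Lambda^j\Big\}.$$
By Lemma \ref{lem:stair}(ii) and self-similarity, we can fix $\delta_0>0$ so that $H=K_j$ and $L=L_j$ satisfy assumption (a) of Theorem \ref{thm:wells} with the plane $O^j\Pi$, for all $j$.

The matrix $A_0$ is positive definite and differs from all $K_j$, so it lies in no $S_j$. By decreasing $\delta_0$ we may assume that
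$$\dist(A_0,S_j)\ge\delta_0\Lambda^j\quad\text{and}\quad\dist(L_j,S_j)\ge2\delta_0\Lambda^j\quad\text{for all }j\in\Z.$$
Up to dilation there are only four pairs $(S_j,L_j)$. Hence the constants in Theorems \ref{thm:wells} and \ref{thm:FJM}(i) on $Q$ do not depend on $j$.

Let $f\in A_0x+W_0^{1,\infty}(Q,\R^3)$ and $0<\delta\le\delta_0$. Put
$$E_j=\{x\in Q:\dist(Df,S_j)\le\delta\Lambda^j\},\qquad Z=Q\setminus\bigcup_jE_j,$$
and $d_j=\dist(Df,S_j\cup L_j)$. We claim that
\begin{equation}\label{eq:level}
\Lambda^{2j}|E_j|\le C_1\int_Qd_j^2,
\end{equation}
with $C_1$ independent of $f$, $j$ and $\delta$. Theorem \ref{thm:wells} leaves two possibilities. If $\int_Q\dist^2(Df,L_j)\le C\int_Qd_j^2$, then \eqref{eq:level} holds because $\dist(Df,L_j)\ge\delta_0\Lambda^j$ on $E_j$. If $\int_Q\dist^2(Df,S_j)\le C\int_Qd_j^2$, then Theorem \ref{thm:FJM}(i) and $\int_QDf=A_0$ give
$$\delta_0^2\Lambda^{2j}\le\dist^2(A_0,S_j)\le C\int_Qd_j^2,$$
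and \eqref{eq:level} follows from $|E_j|\le1$.

Fix $\delta$ with $C_1\delta^2\le\frac12$. Then the integral over $E_j$ in \eqref{eq:level} can be absorbed into the left-hand side. We have $d_j=0$ on $E_i$ for $i<j$ and also on $\{|Df|\le\delta_0\Lambda^j\}$. Everywhere $d_j\le|Df|$. Thus
$$\Lambda^{2j}|E_j|\le C_2\sum_{i>j}\Lambda^{2i}|E_i|+C_2\int_{Z\cap\{|Df|>\delta_0\Lambda^j\}}|Df|^2.$$
We multiply by $\Lambda^{(q-2)j}$ and sum over $j\in\Z$ to obtain
$$\sum_j\Lambda^{qj}|E_j|\le\frac{C_2}{\Lambda^{q-2}-1}\sum_i\Lambda^{qi}|E_i|+C\int_Z|Df|^q.$$
The sums are finite because $f$ is Lipschitz. We fix $q\ge p$ so large that the fraction is at most $\frac12$. Then
\begin{equation}\label{eq:apriori}
|A_0|^q\le\int_Q|Df|^q\le C\int_Z|Df|^q.
\end{equation}

Let $\mathcal N=\{0\}\cup\bigcup_j\{F:\dist(F,S_j)\le\frac12\delta\Lambda^j\}$ and $g(F)=\dist^q(F,\mathcal N)$. If $\dist(F,S_j)>\delta\Lambda^j$ for all $j$, then $|F|\le C\dist(F,S_j)$ for all $j$, and hence $|F|^q\le Cg(F)$. So \eqref{eq:apriori} shows that $g^{qc}(A_0)>0$. By Proposition \ref{prop:envelope}, $g^{qc}$ is continuous and quasiconvex. It vanishes on $\mathcal N$, and it inherits from $g$ frame indifference and the properties in (i). Finally we set
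$$V(F)=\int g^{qc}(FB)\,\omega(B)\,dB,$$
where $\omega$ is a smooth probability density on $\R^{3\times3}$ supported near $I$. The substitution $G=FB$ shows that $V$ is smooth on $\Mp$. If the support of $\omega$ is small enough, then (ii) holds with $\delta_1=\delta/4$, and (iii) holds by continuity. The other properties are preserved by the averaging.
\end{proof}

The last tool is a convex function which will exclude exact minimizers.

\begin{lemma}\label{lem:Phi}
There is a convex, Lipschitz, frame-indifferent function $\Phi\ge0$ on $\R^{3\times3}$, smooth on $\Mp$, such that $\Phi(F)\ge\tr F$ for all $F$. Equality holds for $F=K_j$ with $j$ large, and it holds only if $F$ is symmetric and $F_{12}=0$.
\end{lemma}

\begin{proof}
Let $h$ be a smooth even convex function on $\R$ with $h(t)=|t|$ for $|t|\ge1$ and $h''>0$ on $(-1,1)$. Then $h(t)\ge|t|$. Define
$$\Phi(F)=\sqrt5\,\min\Big\{\sum_{i=0}^3h(|a_i|):a_i\in\R^3,\ F=\sum_{i=0}^3a_i\otimes\nu_i\Big\}.$$
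This function is convex and frame-indifferent. It has linear growth, so it is Lipschitz.

Since $a_i\cdot\nu_i\le\sqrt5\,h(|a_i|)$, we have $\Phi(F)\ge\tr F$. In the case of equality, each $a_i$ of a minimizing decomposition is a multiple of $\nu_i$. Then $F$ is a linear combination of the $P_i$, so it is symmetric with $F_{12}=0$. By Lemma \ref{lem:stair}(i), equality holds for $K_j$ when $j$ is large.

All decompositions of $F$ have the form $a_i=a_i^0(F)+(-1)^iy$ with $y\in\R^3$, where $a_i^0$ is linear in $F$. The function $a\mapsto h(|a|)$ is smooth and convex, and the kernel of its Hessian at $a$ is contained in $\R a$. If $\det F\ne0$, the vectors $a_i$ span $\R^3$. So the Hessian in $y$ of $\sum_ih(|a_i|)$ is positive definite. By the implicit function theorem, the minimizing $y$ depends smoothly on $F\in\Mp$.
\end{proof}

\subsection{Non-existence of minimizers -- proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
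We keep the objects constructed above for the given $p$.

\subsection*{Step 1: Choice of $W$}
Let $\Theta:\R\to[0,\infty)$ be smooth and convex, with $\Theta(t)=0$ for $t\le0$ and $\Theta(t)=t-1$ for $t\ge2$. Then $0\le\Theta'\le1$ and $\Theta(t)\ge t-1$. Put $\kappa=2|K_0|^3/\det K_0$. On $\Mp$ we define
\begin{align*}
W_0(F)&=|F|^2-2\log\det F,\\
W_1(F)&=V(F)+\Phi(F)+\kappa\det F+\Theta\big(|F|^3-\kappa\det F\big)+\Theta\big((\det F)^{-s}-1\big).
\end{align*}
Both functions are smooth and frame-indifferent, and they are quasiconvex when extended by $+\infty$. Indeed, all terms except $V$ are polyconvex. Moreover,
\begin{equation}\label{eq:coercive}
W_1(F)\ge|F|^3+(\det F)^{-s}-3.
\end{equation}
Choose $\beta$ such that $W_1-\beta\le W_0-1$ on $\mathcal C$, and set
$$W=W_0+\Theta(W_1-\beta-W_0+1).$$
Then $W=W_0$ on $\mathcal C$ and $W\ge\max\{W_0,W_1-\beta\}$, and \eqref{eq:growth} holds. We also have $W=W_1-\beta$ wherever $W_1-\beta\ge W_0+1$.

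The function $(a,b)\mapsto a+\Theta(b-a+1)$ is convex and non-decreasing in each variable. So $W$ is quasiconvex by Jensen's inequality. Here we note that $\det(F+D\varphi)>0$ almost everywhere implies $\det F>0$, by \eqref{eq:null}.

\subsection*{Step 2: Choice of $A$ and the minimizing sequence}
Choose $j_0\in4\N$ so large that for all $j\ge j_0$ we have $\Phi(K_j)=\tr K_j$ and, whenever $|F-K_j|\le1$,
$$V(F)=0,\quad\det F\ge1,\quad|F|^3\le\kappa\det F,\quad W_1(F)-\beta\ge W_0(F)+1.$$
This is possible by Lemma \ref{lem:Phi}, Proposition \ref{prop:V}(ii), self-similarity and \eqref{eq:coercive}. For such $F$ we get
\begin{equation}\label{eq:onwells}
W(F)=\Phi(F)+\kappa\det F-\beta\le\tr F+\kappa\det F-\beta+C|F-K_j|.
\end{equation}
Put $A=A_{j_0}=\Lambda^{j_0}A_0$ and $\mu=\tr A+\kappa\det A-\beta$. By Proposition \ref{prop:V}, $V(A)>0$.

Let $f_k$ be the homeomorphisms from Lemma \ref{lem:homeo} with $\varepsilon=1/k$, for large $k$. They converge to $Ax$ uniformly and weakly in $W^{1,p}$. By \eqref{eq:onwells} and \eqref{eq:null},
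\begin{equation}\label{eq:upper}
\I(f_k)\le(\mu+C/k)|\Omega|.
\end{equation}

\subsection*{Step 3: The infimum is not attained}
Let $f\in\mathcal A$ have finite energy. Then $Df\in L^3$. From $W\ge W_1-\beta$ and \eqref{eq:null} we obtain
\begin{equation}\label{eq:lower}
\I(f)\ge\mu|\Omega|+\int_\Omega V(Df)+\int_\Omega\big(\Phi(Df)-\tr Df\big).
\end{equation}
Both integrands are non-negative. Together with \eqref{eq:upper}, this shows that the infimum equals $\mu|\Omega|$, and (ii) follows.

Suppose that $f$ attains the infimum, and extend $\varphi=f-Ax$ by zero to $\R^3$. By \eqref{eq:lower} and Lemma \ref{lem:Phi}, almost everywhere $Df$ is symmetric with zero entry in position $(1,2)$. The same is true of $A$. Hence
$$\partial_2\varphi^1=\partial_1\varphi^2=0\quad\text{and}\quad\partial_1\varphi^3=\partial_3\varphi^1\quad\text{in }\R^3.$$
Since $\varphi$ has compact support, we get first $\varphi^1=\varphi^2=0$ and then $\varphi^3=0$. So $f=Ax$. But \eqref{eq:lower} gives $\I(Ax)\ge(\mu+V(A))|\Omega|>\mu|\Omega|$, a contradiction. This proves (i).
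\end{proof}

\subsection{Stronger coercivity and bounded gradients}

\begin{proof}[Proof of Theorem \ref{thm:more}]
(a) Take $W$, $A$ and $f_k$ from Theorem \ref{thm:main}. We have $\lim_k\I(f_k)<\I(Ax)$, and $\int_\Omega|Df_k|^p$ is bounded by a multiple of $|\Omega|$ which does not depend on $k$ or $\Omega$. So $W(F)+t|F|^p$ has the required properties for small $t>0$.

(b) We carry out the construction with the exponent $3(1+s)$ in \eqref{eq:rho}. The matrices $A_j$ and $K_j$ are symmetric. We may therefore repeat the proof of Proposition \ref{prop:V} with the transposed sets $S_j^T=K_jSO(3)$ and $L_j^T$, using case (b) of Theorem \ref{thm:wells} and averaging over $BF$ instead of $FB$. We obtain a quasiconvex function $V'\ge0$, smooth on $\Mp$, with properties (i)--(iii) of that proposition and with $V'(FR)=V'(F)$ for $R\in SO(3)$. Put $p=4q$, $s'=2q$, $A=A_0^{-1}$ and
$$W(F)=\det F\;V'(F^{-1})+t\big(|F|^p+(\det F)^{-s}\big),\qquad t>0.$$
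This function is frame-indifferent. The growth bounds follow from $q>s$ and
$$\det F\,|F^{-1}|^q\le C|F|^{2q}(\det F)^{1-q}\le C\big(|F|^{4q}+(\det F)^{2-2q}\big).$$

Let $f=Fx+\varphi$ with $\varphi\in C_c^\infty(U,\R^3)$ and $\int_UW(Df)<\infty$. Then $\det F>0$ and $\det Df\ge0$. If $\det Df$ vanished at $x_0$, we would have $\det Df(x)\le C|x-x_0|^2$, and $(\det Df)^{-s}$ would not be integrable. So $f$ is a proper local diffeomorphism of $\R^3$, and hence a diffeomorphism. By a change of variables and the quasiconvexity of $V'$,
$$\int_U\det Df\;V'\big((Df)^{-1}\big)=\int_{FU}V'\big(D(f^{-1})\big)\ge|U|\det F\;V'(F^{-1}).$$
The remaining terms of $W$ are polyconvex, so $W$ is quasiconvex with respect to smooth test functions.

Let $g_k$ be given by Lemma \ref{lem:homeo} on the domain $A\Omega$ with $j_0=0$ and $\varepsilon=1/k$, and let $f_k=g_k^{-1}$. These maps belong to $\mathcal A$, are uniformly Lipschitz and converge uniformly to $Ax$. Each $g_k$ lies in $W^{1,3(1+s)}$, so it maps null sets to null sets, and $f_k$ is piecewise affine. For large $k$ we have $V'((Df_k)^{-1})=0$ almost everywhere, and
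$$\int_\Omega(\det Df_k)^{-s}=\int_{A\Omega}(\det Dg_k)^{1+s}\le C|\Omega|.$$
Thus $\I(f_k)\le Ct|\Omega|$, whereas $\I(Ax)\ge|\Omega|\det A\;V'(A_0)>0$. It suffices to take $t$ small.

For the last assertion we argue as in \cite{BM}. In both cases $m=\inf_{\mathcal A}\I<\I(Ax)$. Given $f\in\mathcal A$, we cover almost all of $\Omega$ by disjoint small homothetic copies of $\Omega$ and place a rescaled copy of $f-Ax$ in each. This keeps the value of $\I$ and makes $\int_\Omega|f-Ax|^2$ as small as we wish. So the infimum of $\I(f)+\int_\Omega|f-Ax|^2$ is also $m$. A minimizer would satisfy both $f=Ax$ and $\I(f)=m$, which is impossible.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Ration. Mech. Anal.} 86, 1984.

\bibitem{AKM} S. Almi, S. Kr\"omer and A. Molchanova. A new example for the Lavrentiev phenomenon in nonlinear elasticity. arXiv:2309.08288.

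\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr. Convex integration and the $L^p$ theory of elliptic equations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 7, 2008.

\bibitem{Ball77} J. M. Ball. Convexity conditions and existence theorems in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.} 63, 1977.

\bibitem{Ball02} J. M. Ball. Some open problems in elasticity. In \emph{Geometry, Mechanics, and Dynamics}, pages 3--59. Springer, 2002.

\bibitem{BJ} J. M. Ball and R. D. James. Incompatible sets of gradients and metastability. \emph{Arch. Ration. Mech. Anal.} 218, 2015.

\bibitem{BM} J. M. Ball and F. Murat. $W^{1,p}$-quasiconvexity and variational problems for multiple integrals. \emph{J. Funct. Anal.} 58, 1984.

\bibitem{BHMR} M. Barchiesi, D. Henao, C. Mora-Corral and R. Rodiac. A Lavrentiev phenomenon in the neo-Hookean model. arXiv:2603.22873.

\bibitem{BK16} B. Bene\v{s}ov\'a and M. Kru\v{z}\'ik. Characterization of gradient Young measures generated by homeomorphisms in the plane. \emph{ESAIM Control Optim. Calc. Var.} 22, 2016.

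\bibitem{BK17} B. Bene\v{s}ov\'a and M. Kru\v{z}\'ik. Weak lower semicontinuity of integral functionals and applications. \emph{SIAM Rev.} 59, 2017.

\bibitem{CM} N. Chaudhuri and S. M\"uller. Rigidity estimate for two incompatible wells. \emph{Calc. Var. Partial Differential Equations} 19, 2004.

\bibitem{CD} S. Conti and G. Dolzmann. On the theory of relaxation in nonlinear elasticity with constraints on the determinant. \emph{Arch. Ration. Mech. Anal.} 217, 2015.

\bibitem{CFM} S. Conti, D. Faraco and F. Maggi. A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions. \emph{Arch. Ration. Mech. Anal.} 175, 2005.

\bibitem{Dacorogna} B. Dacorogna. \emph{Direct Methods in the Calculus of Variations}. Second edition, Springer, 2008.

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr. Simple proof of two-well rigidity. \emph{C. R. Math. Acad. Sci. Paris} 343, 2006.

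\bibitem{DFS} G. De Philippis, A. Figalli and O. Savin. A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Math. Ann.} 357, 2013.

\bibitem{DKMS} G. Dolzmann, B. Kirchheim, S. M\"uller and V. \v{S}ver\'ak. The two-well problem in three dimensions. \emph{Calc. Var. Partial Differential Equations} 10, 2000.

\bibitem{FS} E. B. Fabes and D. W. Stroock. The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations. \emph{Duke Math. J.} 51, 1984.

\bibitem{Faraco} D. Faraco. Milton's conjecture on the regularity of solutions to isotropic equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20, 2003.

\bibitem{Figalli} A. Figalli. \emph{The Monge--Amp\`ere Equation and Its Applications}. European Mathematical Society, 2017.

\bibitem{FHM} M. Foss, W. J. Hrusa and V. J. Mizel. The Lavrentiev gap phenomenon in nonlinear elasticity. \emph{Arch. Ration. Mech. Anal.} 167, 2003.

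\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55, 2002.

\bibitem{GRS} A. Guerra, B. Rai\c{t}\u{a} and M. Schrecker. Compensation phenomena for concentration effects via nonlinear elliptic estimates. \emph{Ars Inven. Anal.}, 2024.

\bibitem{HM} S. Hencl and J. Mal\'y. Jacobians of Sobolev homeomorphisms. \emph{Calc. Var. Partial Differential Equations} 38, 2010.

\bibitem{HO} S. Hencl and J. Onninen. Jacobian of weak limits of Sobolev homeomorphisms. \emph{Adv. Calc. Var.} 11, 2018.

\bibitem{Kinderlehrer} D. Kinderlehrer. Remarks about equilibrium configurations of crystals. In \emph{Material Instabilities in Continuum Mechanics}. Oxford University Press, 1988.

\bibitem{Kristensen} J. Kristensen. A necessary and sufficient condition for lower semicontinuity. \emph{Nonlinear Anal.} 120, 2015.

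\bibitem{Matos} J. P. Matos. Young measures and the absence of fine microstructures in a class of phase transitions. \emph{European J. Appl. Math.} 3, 1992.

\bibitem{Morrey} C. B. Morrey Jr. Quasi-convexity and the lower semicontinuity of multiple integrals. \emph{Pacific J. Math.} 2, 1952.

\bibitem{Muller} S. M\"uller. Variational models for microstructure and phase transitions. In \emph{Lecture Notes in Math.} 1713. Springer, 1999.

\bibitem{MQY} S. M\"uller, T. Qi and B. S. Yan. On a new class of elastic deformations not allowing for cavitation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11, 1994.

\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak. Convex integration for Lipschitz mappings and counterexamples to regularity. \emph{Ann. of Math.} 157, 2003.

\bibitem{Petr} J. Petr. Jacobians of BV homeomorphisms and their weak-* limits. arXiv:2609.11502.

\bibitem{Schmidt} T. Schmidt. $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation. \emph{Adv. Math.} 240, 2013.

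\bibitem{Serre} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35, 2018.

\bibitem{Sverak} V. \v{S}ver\'ak. On the problem of two wells. In \emph{Microstructure and Phase Transition}, IMA Vol. Math. Appl. 54. Springer, 1993.

\end{thebibliography}

\end{document}
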